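\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\mathbf{p}}
\newcommand{\q}{\mathbf{q}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\ii}{\mathtt{i}}
\newcommand{\jj}{\mathtt{j}}
\newcommand{\uu}{\mathtt{u}}
\newcommand{\vv}{\mathtt{v}}
\newcommand{\ww}{\mathtt{w}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dimh}{\dim_{\mathrm H}}
\newcommand{\cdim}{\mathcal{C}\dim_{\mathrm H}}
\newcommand{\gdim}[1]{\mathcal{G}_{#1}\dim_{\mathrm H}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Id}{Id}
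\DeclareMathOperator{\defect}{def}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Global conformal dimension of carpets]{Global conformal dimension of Bedford--McMullen carpets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $d\geq2$, we determine exactly how far quasiconformal self-maps of $\R^d$ can lower the Hausdorff dimension of a Bedford--McMullen carpet with no empty or full column. The answer depends on $d$. In particular, for every $d$ there is a planar carpet whose conformal dimension cannot be approached by quasisymmetric images in $\R^d$.
\end{abstract}

\maketitle

\section{Introduction}

\emph{Quasiconformal} maps of Euclidean space, and \emph{quasisymmetric} maps between metric spaces, distort shapes by a bounded amount but may change Hausdorff dimension \cite{GV}. Two classical invariants record how far the dimension of a set can be lowered. The first is Pansu's \emph{conformal dimension} \cite{Pansu},
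\[
 \cdim X\coloneqq\inf\{\dimh f(X)\colon f\text{ is a quasisymmetry from $X$ onto a metric space}\}.
\]
The second, defined for $X\subset\R^d$, is the \emph{global conformal dimension}, or quasiconformal dimension,
\[
 \gdim{d}X\coloneqq\inf\{\dimh f(X)\colon f\colon\R^d\to\R^d\text{ is quasiconformal}\}.
\]
We refer to \cite{MT,Tyson} for background. One always has $\cdim X\leq\gdim{d}X$. Upper bounds for the global dimension are harder to obtain, since a new metric on $X$ is not enough: the deformed set has to fit in $\R^d$, and the deformation has to extend to the complement. In the standard examples where $\gdim{d}X$ is known, it equals $0$, $1$ or $\dimh X$. It vanishes if $\dimh X<1$ \cite{Kovalev}, it equals $1$ for the Sierpi\'nski gasket \cite{TW}, and it equals $\dimh X$ for the product of a compact set and an interval \cite{BT}.

\subsection{Main results}
We compute $\gdim{d}X$ for the self-affine carpets of Bedford \cite{Bedford} and McMullen \cite{McMullen}, regarded as subsets of $\R^2\times\{0\}\subset\R^d$. Such a carpet $X$ is generated by a pattern of rectangles in a grid with $m$ columns and $n$ rows, where $1<m<n$. Let $N_0,\ldots,N_{m-1}$ be the numbers of rectangles in the columns, let $N_{\min}$ and $N_{\max}$ be the least and the greatest of them, and put
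\[
 \theta=\frac{\log m}{\log n}.
\]
Then $\dimh X=\log_m\sum_iN_i^\theta$. Binder, Hakobyan and Li \cite{BHL} proved that $\cdim X=\dimh X$ if $1\leq N_{\min}=N_{\max}$. Fraser and Tyson \cite{FT} asked about non-uniform fibres, and Anttila \cite{Anttila} recently obtained the following answer, which is our starting point.

\begin{theorem}[Anttila]\label{thm:anttila}
Suppose that $1\leq N_{\min}\leq N_{\max}<n$. If $N_{\min}=1$, then $\cdim X=1$. If $N_{\min}\geq2$ and $\sum_iN_i^{-s_0}=1$, then $\cdim X\leq1+\theta/s_0$, and this bound is smaller than $\dimh X$ unless $N_{\min}=N_{\max}$.
\end{theorem}

The proof constructs abstract metrics on $X$, so it gives no information on $\gdim{d}X$. To the best of our knowledge, it was not known whether any quasiconformal map of the plane lowers the dimension of one of these carpets. Under the same hypothesis, we find the exact value in every ambient dimension. Let $\mathcal P$ be the closed simplex of probability vectors $\q=(q_0,\ldots,q_{m-1})$, and set
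\[
 H(\q)=-\sum_iq_i\log q_i,\qquad V(\q)=\theta\sum_iq_i\log N_i,\qquad E(\q)=\theta H(\q)+(1-\theta)\log m.
\]

\begin{maintheorem}\label{thm:main}
Let $X$ be a Bedford--McMullen carpet with $1\leq N_{\min}\leq N_{\max}<n$, and let $d\geq2$. Then
\[
 \gdim{d}X=\Delta_d\coloneqq1+\min\left\{\frac{V(\q)}{E(\q)}\colon \q\in\mathcal P,\ V(\q)\leq(d-1)H(\q)\right\}.
\]
Moreover, every quasisymmetric image of $X$ in $\R^d$ has Hausdorff dimension at least $\Delta_d$.
\end{maintheorem}

The constraint involving $d$ can be active. The next theorem says exactly when.

\begin{maintheorem}\label{thm:gap}
Let $X$ be as in Theorem~\ref{thm:main}. If $N_{\min}=1$, then $\gdim{d}X=1$ for all $d\geq2$. If $N_{\min}\geq2$, define $u>0$, $\q^*\in\mathcal P$ and $d^*$ by
\[
 \sum_iN_i^{-u}=\frac mn,\qquad q_i^*=\frac nmN_i^{-u},\qquad d^*=1+\frac{V(\q^*)}{H(\q^*)}.
\]
Then the following hold for integers $d\geq2$.
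\begin{enumerate}
\item If $d\geq d^*$, then $\gdim{d}X=\cdim X=1+1/u$.
\item If $d<d^*$, then $\gdim{d}X>\gdim{d+1}X\geq\cdim X$.
\item If $N_{\min}<N_{\max}$, then $\gdim{2}X<1+\theta/s_0<\dimh X$.
\end{enumerate}
The number $d^*$ can be arbitrarily large.
\end{maintheorem}

Thus, for any $d$, there is a planar self-affine set with
\[
 \dimh X>\gdim{2}X>\gdim{3}X>\cdots>\gdim{d}X>\cdim X>1.
\]
For a small example, take $m=2$, $n=9$ and $(N_0,N_1)=(2,8)$. Then $\dimh X\approx1.665$, and Theorem~\ref{thm:anttila} gives $\cdim X\leq1.573$. We obtain $\gdim{2}X\approx1.4493$, while $\gdim{d}X\approx1.4477$ for all $d\geq3$.

Our lower bound does not use the hypothesis $N_{\max}<n$, but our construction does. We do not determine $\gdim{d}X$ for carpets with a full column, nor whether the infimum is attained.

\begin{proof}[Proof of Theorem~\ref{thm:gap} assuming Theorem~\ref{thm:main}]
If $N_i=1$, the point mass at $i$ shows that $\Delta_d=1$. So let $N_{\min}\geq2$. Gibbs' inequality gives $u\sum_iq_i\log N_i-H(\q)\geq\log(n/m)$, with equality only for $\q=\q^*$. After multiplication by $\theta$, this reads $V(\q)/E(\q)\geq1/u$. Hence $\Delta_d\geq1+1/u$, with equality if and only if $d\geq d^*$. In particular $\cdim X\leq1+1/u$. Conversely, a quasisymmetric image $Y$ of $X$ is doubling. By Assouad's theorem, for each $0<\alpha<1$ the $\alpha$-snowflake of $Y$ has a bi-Lipschitz embedding in some $\R^d$; see \cite[Theorems 10.18 and 12.2]{Heinonen}. Therefore $\alpha^{-1}\dimh Y\geq1+1/u$, and (1) follows.

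Let $d<d^*$, and let $\q$ attain $\Delta_d$. The convex function $V-(\Delta_d-1)E$ vanishes at $\q$ and is negative at $\q^*$. Also $0<V(\q)<dH(\q)$. Moving $\q$ slightly towards $\q^*$ thus shows that $\Delta_{d+1}<\Delta_d$, which is (2).

For (3), take $q_i=N_i^{-s_0}$, so that $V(\q)/H(\q)=\theta/s_0$. We have $s_0>\theta$ because $N_{\max}<n$, and $E(\q)>H(\q)$ because $\q$ is not uniform. Hence $\Delta_2<1+\theta/s_0$.

Finally, let $m=2$, $(N_0,N_1)=(2,4)$ and $n\to\infty$. Then $q_1^*\leq2^{-u}\leq2/n$, so $H(\q^*)=O(n^{-1}\log n)$. Since $V(\q^*)\geq(\log2)^2/\log n$, we get $d^*\to\infty$.
\end{proof}

\subsection{Why the ambient dimension matters}
The formula can be read as follows. Suppose that horizontal length is redistributed so that almost all of it is carried by the columns whose digits have frequencies $\q$. Above these columns there are about $e^{k(H+V)}$ approximate squares of level $k$, and their new diameter is about $e^{-kH}$. This gives the dimension $1+V/H$, whose minimum is the bound in Theorem~\ref{thm:anttila}.

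However, the number of squares above a column of level $k$ depends only on its first $\theta k$ digits. If length is distributed uniformly over the remaining digits, the dimension seen at level $k$ drops to $1+V/E$. This is possible only along a sparse sequence of levels, which is enough for the Hausdorff dimension. At the levels in between, the image still has dimension $1+V/H$, and in $\R^d$ this cannot exceed $d$. Theorem~\ref{thm:main} says that this volume constraint is the only additional obstruction in $\R^d$. By contrast, Mackay \cite{Mackay} showed that no quasisymmetry lowers the Assouad dimension of these carpets.

\subsection{Idea of the proof and structure of the article}
At small scales, $X$ is contained in long horizontal tubes. In Section~\ref{sec:maps}, we spread the subtubes of each tube evenly over its $(d-1)$-dimensional cross-section, and then stretch and compress them lengthwise. Composing such maps through the scales goes back to Gehring and V\"ais\"al\"a \cite{GV}, whose maps are similarities on the pieces of the next generation. Ours are only nearly conformal there, so we remove the error before each new step to keep the dilatation bounded.

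In Section~\ref{sec:upper}, we choose the stretching by a greedy rule which always respects the available volume. Reweighting the columns is the idea of \cite{Anttila}, and concentrating length on a few intervals is reminiscent of Tukia's example \cite{Tukia}.

The lower bound is proved in Section~\ref{sec:lower}. As in \cite{Hakobyan,BHL}, we use horizontal chains and distribute mass along them in proportion to diameters in the image. The new step is to turn the volume bound in $\R^d$ into a constraint on the digit frequencies of a typical point.

\section{Preliminaries}

We write $|A|$ for the diameter of a set, and $\|\cdot\|$ for the operator norm of a linear or bilinear map.

\subsection{Quasisymmetric and quasiconformal mappings}
An embedding $f\colon X\to\R^d$ is \emph{$\eta$-quasisymmetric}, for a homeomorphism $\eta$ of $[0,\infty)$, if $|x-y|\leq t|x-z|$ implies $|f(x)-f(y)|\leq\eta(t)|f(x)-f(z)|$. The definition for a metric target is the same. If $A\subset X$ is compact, $z\in A$, $z'\in X$ and $t>0$, it follows that
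\begin{equation}\label{eq:qs}
\begin{aligned}
 |z-z'|\leq t|A|&\implies|f(z)-f(z')|\leq\eta(2t)|f(A)|,\\
 |A|\leq t|z-z'|&\implies|f(A)|\leq2\eta(t)|f(z)-f(z')|.
\end{aligned}
\end{equation}
A homeomorphism $f\in W^{1,d}_{\mathrm{loc}}$ of $\R^d$ is \emph{$K$-quasiconformal} if $\|Df\|^d\leq K|\det Df|$ almost everywhere. Such maps are quasisymmetric \cite[Theorem 11.14]{Heinonen}. A sequence of $K$-quasiconformal maps which equal the identity outside a fixed ball has a subsequence converging uniformly to a quasiconformal map \cite{Vaisala}.

\subsection{Bedford--McMullen carpets}
Let $[m]=\{0,\ldots,m-1\}$ and $\Lambda\subset[m]\times[n]$. The associated carpet is
\[
 X=\Big\{\sum_{p\geq1}(i_pm^{-p},j_pn^{-p})\colon(i_p,j_p)\in\Lambda\text{ for all }p\Big\},
\]
and $N_i=\#\{j\colon(i,j)\in\Lambda\}$. We always assume that $N_{\min}\geq1$. For a word $\ii=i_1i_2\cdots$, we write $\ii(p,p']=i_{p+1}\cdots i_{p'}$ and $\ii|_p=\ii(0,p]$. If $\ii\in[m]^k$, then $|\ii|=k$, $N_\ii=N_{i_1}\cdots N_{i_k}$, and $I_\ii\subset[0,1]$ is the closed $m$-adic interval coded by $\ii$.

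Let $L(k)=\lfloor\theta k\rfloor$. An \emph{approximate square of level $k$ above $\ii\in[m]^k$} is the product $Q$ of $I_\ii$ and the closed $n$-adic interval coded by a word $\jj\in[n]^{L(k)}$ with $(i_p,j_p)\in\Lambda$ for $p\leq L(k)$. Its height is between $m^{-k}$ and $nm^{-k}$. There are $N_{\ii|_{L(k)}}$ such squares above $\ii$, and at most $m^{2k}$ of level $k$ in total. We denote by $X_Q\subset Q$ the compact set of points of $X$ which have a coding extending $\ii$ and $\jj$. It projects onto $I_\ii$, so $m^{-k}\leq|X_Q|\leq2nm^{-k}$.

\subsection{Entropy}
Let $\e\in\mathcal P$ be the uniform vector. The function $(d-1)H-V$ is concave. It is non-negative at $\e$, and positive there if $N_{\max}<n$. Let $\q(\ii)\in\mathcal P$ be the vector of digit frequencies of a finite word $\ii$. At most $e^{kH(\q)}$ words of length $k$ have frequencies $\q$, so
\begin{equation}\label{eq:types}
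 \sum_{\ii\in[m]^k}e^{-kH(\q(\ii))}\leq(k+1)^m.
\end{equation}

\begin{lemma}\label{lem:typical}
Let $H(\q)>0$ and $\eps>0$. For all large $p$, there are at least $e^{p(H(\q)-\eps)}$ non-constant words in $[m]^p$ all of whose subwords $\vv$ satisfy $\theta\log N_\vv\leq|\vv|V(\q)+\eps p$.
\end{lemma}
\begin{proof}
Choose the digits of $\ww\in[m]^p$ independently with law $\q$. By the strong law of large numbers, with probability tending to one, $\ww$ is non-constant, has probability at most $e^{-p(H(\q)-\eps/2)}$, and satisfies $|\theta\log N_{\ww|_j}-jV(\q)|\leq\eps p/2$ for all $j\leq p$.
\end{proof}

\section{Quasiconformal deformations of Bedford--McMullen carpets}\label{sec:maps}

In this section and the next, $N_{\max}<n$ and $d\geq2$. Fix $\Gamma\geq1$. For a large integer $b$, put
\[
 a=\lceil2\log_mb\rceil,\qquad r_k=m^{-kb},\qquad l_k=L(kb)-1.
\]
The construction proceeds in stages $k\geq k_0$, where $k_0$ is large depending on $b$. In particular $l_{k+1}\leq kb$.

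The \emph{block} of a word $\ii$ at stage $k$ is $\ii(kb,(k+1)b]$. The first $b-a$ digits of the block form its \emph{head}. A \emph{rule} assigns to every $k\geq k_0$ and $\uu\in[m]^{l_{k+1}}$ a set $\W_k(\uu)\subset[m]^{b-a}$ such that
\begin{equation}\label{eq:volume}
 N_{\uu(l_k,l_{k+1}]}\leq(\#\W_k(\uu))^{d-1}.
\end{equation}
Stage $k$ \emph{accepts} $\ii$ if the head of $\ii$ at that stage belongs to $\W_k(\ii|_{l_{k+1}})$, and \emph{rejects} it otherwise. The stage is \emph{regular} for $\ii$ if the digits $i_p$ with $l_{k+1}<p\leq kb-3\log_mk$ are neither all $0$ nor all $m-1$. Define
\[
 w_k(\ii)=\begin{cases}
 m^{-a}/\#\W_k(\ii|_{l_{k+1}})&\text{if stage $k$ is regular and accepts $\ii$},\\
 e^{-\Gamma b}&\text{if stage $k$ is regular and rejects $\ii$},\\
 1&\text{if stage $k$ is not regular}.
 \end{cases}
\]
Our aim is to show that every rule is realised by a quasiconformal map.

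\begin{theorem}\label{thm:maps}
There is $C=C(m,n,d,\Gamma)$ such that the following holds if $b$ is large enough and $k_0$ is large enough depending on $b$. For every rule, there is a quasiconformal map $f\colon\R^d\to\R^d$ such that
\begin{equation}\label{eq:diam}
 |f(Q)|\leq C^k\prod_{j=k_0}^{k-1}w_j(\ii)
\end{equation}
whenever $k>k_0$ and $Q$ is an approximate square of level $kb$ above $\ii$. Moreover, $f$ is smooth on each segment $\{x_0\}\times[0,1]$ for which $x_0\in[0,1]$ is an $m$-adic rational.
\end{theorem}

Throughout the section, $C$ and the constants in $O(\cdot)$ depend only on $m,n,d,\Gamma$. Those in $O_b(\cdot)$ may also depend on $b$. We write points of $\R^d$ as $(x,y)\in\R\times\R^{d-1}$.

\subsection{Tubes and cells}
For $\uu\in[m]^{l_k}$, consider the union of the $N_\uu$ closed $n$-adic intervals coded by the words $\jj\in[n]^{l_k}$ with $(u_p,j_p)\in\Lambda$ for all $p$. These intervals have length $n^{-l_k}\in[3r_k,n^2r_k]$. Since $N_{\max}<n$, each component of the union consists of fewer than $2n$ of them. Enlarge each component to the union of the intervals $[pr_k,(p+1)r_k]$, $p\in\mathbb Z$, which meet it. We call the resulting intervals the \emph{bands} of $\uu$. They have length $O(r_k)$ and are at least $r_k$ apart.

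For a band $J$, let $J^+$ and $J^\circ$ be the open neighbourhoods of $J\times\{0\}$ in $\R^{d-1}$ of radii $r_k/3$ and $r_k/6$. The convex sets $I_\uu\times J^+$ are the \emph{tubes} of stage $k$. They have disjoint interiors, and each approximate square of level $kb$ lies in one of them.

A \emph{cell} of stage $k$ is a set $I\times J^+$, where $I=I_\uu$ for some $\uu\in[m]^{l_{k+1}}$ and $J$ is a band of $\uu|_{l_k}$. Thus each tube is a union of cells. Let $J_0,\ldots,J_{A-1}$ be the bands of $\uu$ contained in $J$, in increasing order. Then
\begin{equation}\label{eq:children}
 1\leq A\leq2nN_{\uu(l_k,l_{k+1}]}.
\end{equation}
The tubes of stage $k+1$ in the cell are the sets $I\times J_\alpha^+$, and the closures of the $J_\alpha^+$ are disjoint subsets of $J^\circ$. For fixed $b$, only finitely many configurations $(J,J_0,\ldots,J_{A-1})$ occur, up to translation and scaling by $r_k$.

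The interval $I$ is much longer than $k^2r_k$. For $j=1,2,3$, choose smooth functions $\chi_j\colon I\to[0,1]$ such that $\chi_j(x)=0$ if $\dist(x,\partial I)\leq(2j-1)k^2r_k$, $\chi_j(x)=1$ if $\dist(x,\partial I)\geq2jk^2r_k$, and $|\chi_j^{(p)}|\leq C(k^2r_k)^{-p}$ for $p\leq3$.

\subsection{Deforming a cell}
Fix a cell as above, and let $\W=\W_k(\uu)$. The \emph{middle} of the cell is the set of points $(x,y)\in I\times J^\circ$ with $\dist(x,\partial I)>2k^2r_k$.

\begin{lemma}\label{lem:deform}
There are a diffeomorphism $g$ of $\R^d$ and a function $\lambda\colon I\to(0,4m^{b-a}]$ with the following properties.
\begin{enumerate}
\item The map $g$ is the identity outside a compact subset of the middle of the cell. It moves points by $O(r_k)$ and is $O_b(1)$-bi-Lipschitz.
\item On each tube $I\times J_\alpha^+$, we have $\|Dg-\lambda(x)\Id\|+r_{k+1}\|D^2g\|\leq C\lambda(x)/b$.
\item If $\ii\in[m]^{(k+1)b}$ extends $\uu$ and $x\in I_\ii$, then $m^{-b}\lambda(x)\leq4w_k(\ii)$.
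\end{enumerate}
\end{lemma}
\begin{proof}
\textbf{Step 1: the horizontal map.}
Fix a smooth function with values in $[0,1]$ which is compactly supported in $(0,1)$ and equals $1$ on $[1/3,2/3]$. Let $\beta_\ww$ be its affine copy on $I_\ww$. Put
\[
 v=-\Gamma b+\Big(\Gamma b+\log\frac{m^{b-a}}{\#\W}\Big)\sum_{\ww\in\W}\beta_\ww,
\]
and extend $v$ with period $1$. Define $h$ by $h(0)=0$ and $h'=e^v/\int_0^1e^v$. Then $h(x)-x$ has period $1$. Since $\int_0^1e^v\geq1/3$, we have
\begin{equation}\label{eq:h}
 h'\leq3m^{b-a}/\#\W\ \text{ everywhere},\qquad h'\leq3e^{-\Gamma b}\ \text{ on }I_\ww\text{ for }\ww\in[m]^{b-a}\setminus\W.
\end{equation}
Also $|v'|\leq Cbm^{b-a}$ and $|v''|\leq Cbm^{2(b-a)}$. As $m^a\geq b^2$, it follows that
\[
 m^{-b}|h''|+m^{-2b}|h'''|\leq Ch'/b.
\]
On $I$, let
\[
 \tilde h(x)=x+\chi_3(x)\big(r_kh(x/r_k)-x\big),\qquad\lambda=\tilde h'.
\]
Up to errors $O_b(k^{-2})$, the functions $\lambda$, $r_k\lambda'$ and $r_k^2\lambda''$ equal $1-\chi_3+\chi_3h'$, $\chi_3h''$ and $\chi_3h'''$, where the derivatives of $h$ are evaluated at $x/r_k$. So for large $k_0$, the function $\lambda$ is bounded below by a positive constant depending only on $b$, and
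\begin{equation}\label{eq:lambda}
 \lambda\leq4m^{b-a}/\#\W,\qquad r_{k+1}|\lambda'|+r_{k+1}^2|\lambda''|\leq C\lambda/b.
\end{equation}
If stage $k$ is regular for $\ii$ and $x\in I_\ii$, then $\dist(x,\partial I)\geq k^3r_k$, and hence $\lambda(x)=h'(x/r_k)$. Thus (3) follows from \eqref{eq:h} and \eqref{eq:lambda}.

\textbf{Step 2: spreading the tubes.}
Let $c$ be the centre of $J^+$ and $c_\alpha$ the centre of $J_\alpha^+$. Put $P=\lceil A^{1/(d-1)}\rceil$. Let $\alpha_1,\ldots,\alpha_{d-2}$ be the last $d-2$ digits of $\alpha$ in base $P$, and set
\[
 c_\alpha^*=c+\frac{r_k}{10\sqrt d}\Big(\frac{\alpha}{P^{d-1}},\frac{\alpha_1}P,\ldots,\frac{\alpha_{d-2}}P\Big),\qquad\delta=\frac{r_k}{50\sqrt d\,P}.
\]
The points $c_\alpha^*$ are at least $5\delta$ apart, so the closed balls $\overline B(c_\alpha^*,2\delta)$ are disjoint subsets of $J^\circ$. By \eqref{eq:volume} and \eqref{eq:children}, we have $P\leq C\#\W$. Therefore, for large $b$,
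\begin{equation}\label{eq:fit}
 \frac{4m^{b-a}}{\#\W}\,|J_\alpha^+|\leq\frac{Cr_k}{b^2P}<\delta.
\end{equation}

Since $P^{d-1}\leq CN_{\max}^{\theta b}=o(m^b)$, the first coordinates of consecutive points $c_\alpha^*$ differ by much more than $r_{k+1}$. Consider the closures of the sets $J_\alpha^++t(c_\alpha^*-c_\alpha)$. Their projections to the first axis are disjoint and in the same order for $t=0$ and for $t=1$, and hence for all $t\in[0,1]$. By convexity, they stay in $J^\circ$. Choose a smooth time-dependent vector field, compactly supported in $J^\circ$, which equals $c_\alpha^*-c_\alpha$ on the $\alpha$th moving set. Its flow $\Phi_t$ satisfies $\Phi_t(y)=y+t(c_\alpha^*-c_\alpha)$ on $J_\alpha^+$.

\textbf{Step 3: the map.}
Choose smooth functions $0\leq\zeta_\alpha\leq1$, equal to $1$ on $B(c_\alpha^*,\delta)$ and supported in $B(c_\alpha^*,2\delta)$. Let $\Theta_t$ be the flow of the field $\sum_\alpha\zeta_\alpha(y)(y-c_\alpha^*)$. For $x\in I$, define
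\begin{gather*}
 g_1(x,y)=(x,\Phi_{\chi_2(x)}(y)),\qquad g_2(x,y)=(x,\Theta_{\log\lambda(x)}(y)),\\
 g_3(x,y)=\Big(x+\sum_\alpha\zeta_\alpha(y)(\tilde h(x)-x),\,y\Big),
\end{gather*}
and extend these maps by the identity. They are diffeomorphisms; for $g_3$, this holds because a convex combination of $1$ and $\lambda$ is positive. Let $g=g_3\circ g_2\circ g_1$. We choose $\Phi$ and the $\zeta_\alpha$ once for each of the finitely many rescaled configurations. Together with the bounds on $\lambda$ and $\chi_2$, this gives (1).

Note that $\tilde h(x)=x$ and $\lambda(x)=1$ wherever $\chi_2(x)<1$. By \eqref{eq:lambda} and \eqref{eq:fit}, on $I\times J_\alpha^+$ we therefore have
\[
 g(x,y)=\big(\tilde h(x),\ c_\alpha+\chi_2(x)(c_\alpha^*-c_\alpha)+\lambda(x)(y-c_\alpha)\big).
\]
Here $|y-c_\alpha|=O(r_{k+1})$ and $|c_\alpha^*-c_\alpha|=O(r_k)$. Differentiating and using \eqref{eq:lambda} gives (2).
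\end{proof}

\subsection{Removing the accumulated error}
By Gram--Schmidt, an invertible matrix $M$ can be written uniquely as a positive multiple of $UR(M)$, where $U$ is orthogonal and $R(M)$ is upper triangular with positive diagonal and top left entry $1$. The map $R$ is smooth, and it is unchanged when $M$ is multiplied on the left by a conformal matrix. We measure the failure of conformality by
\[
 \defect M=\|R(M)-\Id\|.
\]

\begin{lemma}\label{lem:correct}
Let $b^{-1/4}\leq\eps\leq2b^{-1/4}$. Suppose that a diffeomorphism $F$ satisfies
\begin{equation}\label{eq:good}
 \defect DF\leq\eps,\qquad r_k\|D^2F\|\leq b^{-1/2}\|DF\|
\end{equation}
on a cell $I\times J^+$ of stage $k$. Then there is a diffeomorphism $\psi$, equal to the identity outside a compact subset of the interior of the cell, which moves points by $O(r_k)$, satisfies $\|D\psi-\Id\|\leq1/2$, and has the following property. On $I\times J^\circ$, the map $G=F\circ\psi$ satisfies
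\[
 \defect DG\leq\eps+k^{-3/2},\qquad r_k\|D^2G\|\leq Cb^{-1/2}\|DG\|,
\]
and on the middle of the cell, $\defect DG\leq Cb^{-1/2}$.
\end{lemma}
\begin{proof}
By \eqref{eq:good}, the function $R(DF)$ is $Cb^{-1/2}r_k^{-1}$-Lipschitz on the cell. Let $c$ be the centre of $J^+$, and put
\[
 R_0(x)=R(DF(x,c)),\qquad S_0=R_0^{-1}-\Id.
\]
The first column of $S_0$ vanishes. Let $S$ be a mollification of $S_0$ at scale $r_k$. On the support of $\chi_1$,
\[
 \|S\|\leq Cb^{-1/4},\qquad\|S-S_0\|+r_k\|S'\|+r_k^2\|S''\|\leq Cb^{-1/2}.
\]
Choose a smooth function $0\leq\xi\leq1$, compactly supported in $J^+$, with $\xi=1$ on $J^\circ$ and $|\nabla\xi|\leq C/r_k$. Define
\[
 \psi(x,y)=(x,y)+\chi_1(x)\xi(y)S(x)(0,y-c).
\]
Then $\|D\psi-\Id\|\leq Cb^{-1/4}\leq1/2$, so $\psi$ is a diffeomorphism, and it preserves the cell. On $I\times J^\circ$, we have $r_k\|D^2\psi\|\leq Cb^{-1/2}$, which gives the bound on $D^2G$. On the same set,
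\[
 D\psi=(1-\chi_1)\Id+\chi_1R_0^{-1}+O(\chi_1b^{-1/2}+k^{-2}).
\]
Let $R_1=R(DF(\psi(x,y)))$. Then $R_1=R_0(x)+O(b^{-1/2})$, so
\[
 R_1D\psi=(1-\chi_1)R_1+\chi_1\Id+O(\chi_1b^{-1/2}+k^{-2}).
\]
The matrix $(1-\chi_1)R_1+\chi_1\Id$ is fixed by $R$, the map $R$ is Lipschitz near $\Id$, and $R(DG)=R(R_1D\psi)$. Consequently
\[
 \defect DG\leq(1-\chi_1)\eps+C\chi_1b^{-1/2}+Ck^{-2}.
\]
For large $b$ and $k_0$, this gives both remaining estimates.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:maps}]
Let $\eps_k=b^{-1/4}+\sum_{j=k_0}^{k-1}j^{-3/2}$. This is at most $2b^{-1/4}$ if $k_0$ is large. We construct diffeomorphisms $F_k$ which satisfy \eqref{eq:good}, with $\eps=\eps_k$, on every tube of stage $k$. Start with $F_{k_0}=\Id$. Given $F_k$, let $g_k$ and $\psi_k$ be the maps which are given in each cell of stage $k$ by Lemmas~\ref{lem:deform} and~\ref{lem:correct}, and which are the identity elsewhere. Set
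\[
 G=F_k\circ\psi_k,\qquad F_{k+1}=G\circ g_k.
\]

Let $z=(x,y)$ lie in a tube of stage $k+1$. If $z$ is in the middle of the cell containing this tube, then so is $g_k(z)$, and the two lemmas give
\[
 \defect DF_{k+1}(z)\leq C(b^{-1/2}+b^{-1})\leq\eps_{k+1}.
\]
Otherwise $g_k$ is the identity near $z$, and $\defect DF_{k+1}(z)\leq\eps_k+k^{-3/2}=\eps_{k+1}$. In both cases, the chain rule and the bound $\lambda\leq4m^{b-a}$ give
\[
 \frac{r_{k+1}\|D^2F_{k+1}(z)\|}{\|DF_{k+1}(z)\|}\leq Cm^{-b}\lambda(x)b^{-1/2}+\frac Cb\leq b^{-1/2}.
\]
This completes the induction.

Outside the tubes of stage $k$, we have $F_{k+1}=F_k$. On each such tube, $F_{k+1}$ is an $O_b(1)$-bi-Lipschitz self-map of the tube followed by $F_k$, and $\defect DF_k\leq2b^{-1/4}$ there. Hence all the $F_k$ are $K$-quasiconformal for one $K$. They equal the identity outside a fixed ball, so a subsequence converges uniformly to a quasiconformal map $f$. An $m$-adic rational $x_0\in[0,1]$ is an endpoint of $m$-adic intervals of all large levels. So the sequence $F_k$ is eventually constant on $\{x_0\}\times[0,1]$, and $f$ is smooth there.

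It remains to prove \eqref{eq:diam}. By \eqref{eq:good} and convexity, the values of $\|DF_j\|$ at two points of a tube of stage $j$ at distance $O(r_j)$ are comparable. Let $Q$ be an approximate square of level $kb$ above $\ii$, and fix $z\in Q$. For $k_0\leq j<k$, the chain rule and parts (2) and (3) of Lemma~\ref{lem:deform} now give
\[
 r_{j+1}\|DF_{j+1}(z)\|\leq Cw_j(\ii)\,r_j\|DF_j(z)\|.
\]
For $j>k$, the map $F_k^{-1}\circ F_j$ preserves each tube of stage $k$ and moves points by $O(r_k)$. Therefore $|F_j(Q)|\leq Cr_k\|DF_k(z)\|$. Letting $j\to\infty$ along the subsequence proves \eqref{eq:diam}.
\end{proof}

\section{Upper bound for the global conformal dimension}\label{sec:upper}

We now choose a rule for which Theorem~\ref{thm:maps} gives the upper bound in Theorem~\ref{thm:main}.

\begin{proposition}\label{prop:upper}
For every $t>\Delta_d$, there is a quasiconformal map $f$ of $\R^d$ with $\dimh f(X)\leq t$.
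\end{proposition}

\subsection{The rule}
Put $s=t-1>0$. Moving a minimiser for $\Delta_d$ slightly towards $\e$, we find $\q$ with
\[
 V(\q)<sE(\q),\qquad V(\q)<(d-1)H(\q).
\]
We may assume that $V(\q)\leq V(\e)$, since otherwise $\e$ has these properties too. By concavity, $(d-1)H-V$ has a positive minimum on the segment from $\e$ to $\q$. We can therefore choose points $\e=\q_0,\q_1,\ldots,\q_T=\q$ on this segment such that
\begin{equation}\label{eq:chain}
 V(\q_{r+1})\leq V(\q_r)<(d-1)H(\q_{r+1}),\qquad0\leq r<T.
\end{equation}
Set $M=\sum_{r=0}^T(5/\theta)^r$ and $\sigma=(1-\theta^{1/3})/2$. Fix $\Gamma\geq1$ so large that
\begin{equation}\label{eq:Gamma}
 s\Gamma\geq M(\log n+s\log m),\qquad\sigma\Gamma\geq3\log m.
\end{equation}
We next take $\eps>0$ small, then $b$ large, and then $k_0$ large. By Lemma~\ref{lem:typical}, there are sets $\W^r\subset[m]^{b-a}$ of non-constant words such that
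\begin{equation}\label{eq:Wr}
 \#\W^r\geq e^{b(H(\q_r)-\eps)},\qquad\theta\log N_\vv\leq|\vv|V(\q_r)+\eps b
\end{equation}
for all subwords $\vv$ of words in $\W^r$. Since $\theta\log N_{\max}<\log m$, the set $\W^0$ satisfies \eqref{eq:volume} for every $\uu$.

Fix integers $\kappa_1<\kappa_2<\cdots$ with $\kappa_{\nu+1}/\kappa_\nu\to\infty$. A stage $j$ is \emph{resting} if $\theta\kappa_\nu\leq j<\kappa_\nu$ for some $\nu$. At a resting stage, let $\W_j(\uu)=\W^0$. At any other stage, let $\W_j(\uu)=\W^r$, where $r\leq T$ is the largest index for which \eqref{eq:volume} holds. The index used is the \emph{type} of the stage, and it depends on the word. Let $f$ be the map which Theorem~\ref{thm:maps} gives for this rule.

The \emph{parents} of stage $j$ are the stages whose blocks contain a position in $(l_j,l_{j+1}]$. There are at most two, and they lie within distance $2$ of $\theta j$. Hence each stage is a parent of at most $5/\theta$ stages.

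\begin{lemma}\label{lem:type}
Let $r<T$ and fix a word $\ii$. Suppose that stage $j$ is not resting, and that all its parents accept $\ii$ and have type at least $r$. Then stage $j$ has type at least $r+1$.
\end{lemma}
\begin{proof}
The word $\ii(l_j,l_{j+1}]$ has length at most $\theta b+1$. It consists of at most two subwords of accepted heads and at most $2a$ other digits. By \eqref{eq:chain} and \eqref{eq:Wr}, for small $\eps$ and large $b$,
\[
 \log N_{\ii(l_j,l_{j+1}]}\leq b\big(V(\q_r)+3\eps/\theta\big)\leq(d-1)b\big(H(\q_{r+1})-\eps\big)\leq(d-1)\log\#\W^{r+1}.\qedhere
\]
\end{proof}

\subsection{Hausdorff dimension of the image}
\begin{proof}[Proof of Proposition~\ref{prop:upper}]
We divide the points of $X$ into three classes according to the word $\ii\in[m]^{\mathbb N}$ in their coding.

\textbf{Case 1: the digits are eventually all $0$ or all $m-1$.}
These points lie on countably many segments on which $f$ is smooth, so their image has dimension at most $1$.

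\textbf{Case 2: Case 1 does not hold, and infinitely many stages are not regular.}
If stage $j$ is not regular, then the positions in $(l_{j+1},jb-3\log_mj]$ lie in a maximal run of the digit $0$ or of the digit $m-1$. Let $p$ be the first position of this run. Then $p\leq\theta(j+1)b$, so for large $j$ the run continues beyond position $\theta^{-2/3}p$. All runs are finite, so arbitrarily large $p$ occur.

For such a large $p$, put $k=\lfloor\theta^{-2/3}p/b\rfloor$, and consider the stages $j'$ with $\theta^{-1/3}p/b\leq j'<k$. There are at least $\sigma k$ of them. Each is regular, since $l_{j'+1}<p-1$, $p\leq j'b-3\log_mj'$ and $i_{p-1}\neq i_p$. Each rejects $\ii$, since its head is constant. By \eqref{eq:diam} and \eqref{eq:Gamma}, our point thus lies, for infinitely many $k$, in an approximate square $Q$ of level $kb$ with $|f(Q)|\leq C^km^{-3kb}$. The sum of $|f(Q)|$ over all such squares is at most $\sum_k(Cm^{-b})^k<\infty$. So the image of this class also has dimension at most $1$.

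\textbf{Case 3: all stages $j\geq j_0$ are regular, for some $j_0\geq k_0$.}
By countable stability, we may fix $j_0$. Let $k=\kappa_\nu$ with $\nu$ large. Let $\mathcal I$ be the set of words $\ii\in[m]^{kb}$ for which all stages in $[j_0,k)$ are regular, and put $w(\ii)=\prod_{j=j_0}^{k-1}w_j(\ii)$. Given the earlier digits, the sum of $w_j$ over all blocks at a regular stage $j$ is at most $1+m^be^{-\Gamma b}\leq2$. Hence
\begin{equation}\label{eq:length}
 \sum_{\ii\in\mathcal I}w(\ii)\leq m^{j_0b}2^k.
\end{equation}

We claim that, uniformly over $\ii\in\mathcal I$,
\begin{equation}\label{eq:pointwise}
 \log\big(N_{\ii|_{L(kb)}}w(\ii)^s\big)\leq kb\big(V(\q)-sE(\q)+C_1\eps\big)+o(k)
\end{equation}
as $\nu\to\infty$, where $C_1$ depends only on $\theta$ and $s$. The stages $\theta k\leq j<k$ are resting, so each of them satisfies $w_j(\ii)\leq e^{-b(\log m-\eps)}$. For $j_0\leq j<\theta k$, put
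\[
 x_j=\log N_{\ii(jb,(j+1)b]}+s\log w_j(\ii),\qquad\beta=V(\q)/\theta-sH(\q)\geq-s\log m.
\]
Call $j$ \emph{good} if it has type $T$ and accepts $\ii$. For good $j$, \eqref{eq:Wr} gives $x_j\leq b(\beta+(2/\theta+s)\eps)$. For every $j$, we have
\[
 x_j\leq b\log n\leq b\beta+b(\log n+s\log m),
\]
and this bound improves by $s\Gamma b$ if stage $j$ rejects $\ii$.

Let $j_1=\theta^{-T}(\kappa_{\nu-1}+j_0+2T)$, so that $j_1=o(k)$. If $j_1\leq j<\theta k$, then $j$ and its ancestors within $T$ generations lie in $[\kappa_{\nu-1}+j_0,\theta k)$, and none of them is resting. By Lemma~\ref{lem:type} and induction, $j$ is good unless one of these stages rejects $\ii$. Each rejecting stage affects at most $M$ stages in this way. The first inequality in \eqref{eq:Gamma} therefore gives
\[
 \sum_{j_0\leq j<\theta k}x_j\leq\theta kb\big(\beta+(2/\theta+s)\eps\big)+o(k).
\]
The blocks with $j<\theta k$ cover the first $L(kb)$ positions. Adding the contribution of the resting stages proves \eqref{eq:pointwise}.

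The points under consideration are covered by the approximate squares $Q$ of level $kb$ above the words in $\mathcal I$. By \eqref{eq:diam}, \eqref{eq:length} and \eqref{eq:pointwise},
\[
 \sum_Q|f(Q)|^t\leq C^{tk}\sum_{\ii\in\mathcal I}N_{\ii|_{L(kb)}}w(\ii)^{1+s}\leq(2C^t)^ke^{kb(V(\q)-sE(\q)+C_1\eps)+o(k)}.
\]
We have $V(\q)<sE(\q)$, and $C$ does not depend on $b$. So for small $\eps$ and large $b$, the right-hand side tends to zero as $\nu\to\infty$. The image of this class thus has dimension at most $t$.
\end{proof}

\section{Lower bound for images in $\R^d$}\label{sec:lower}

We begin with a lemma on sequences of frequencies. The volume bound will relate the frequencies at the two levels $L(k)$ and $k$, and the lemma converts this into a constraint on a single vector.

\begin{lemma}\label{lem:frequencies}
Let $\tau\geq0$, and let $\q_k\in\mathcal P$ satisfy
\[
 \limsup_{k\to\infty}\big(V(\q_{L(k)})-(d-1)H(\q_k)\big)\leq\tau.
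\]
Then, for each accumulation point $\p$ of $(\q_k)$, there is $\q\in\mathcal P$ with
\[
 V(\q)\leq V(\p),\qquad H(\q)\geq H(\p),\qquad V(\q)\leq(d-1)H(\q)+\tau.
\]
\end{lemma}
\begin{proof}
We may assume that $V(\p)>(d-1)H(\p)+\tau$, since otherwise $\q=\p$ works. Let $h=\liminf_kH(\q_k)$. Pass to a subsequence along which $H(\q_k)\to h$ and $\q_{L(k)}$ converges to some $\p'$. Then $V(\p')\leq(d-1)h+\tau$, and both $H(\p)$ and $H(\p')$ are at least $h$. In particular $V(\p')<V(\p)$ and $V(\p')\leq(d-1)H(\p')+\tau$.

If $H(\p')\geq H(\p)$, take $\q=\p'$. Otherwise, take $\q$ on the segment from $\p'$ to $\e$ with $H(\q)=H(\p)$. By concavity, $V(\q)\leq(d-1)H(\q)+\tau<V(\p)$.
\end{proof}

\begin{proposition}\label{prop:lower}
Suppose that $N_{\min}\geq2$ and $d\geq2$. If $f\colon X\to\R^d$ is a quasisymmetric embedding, then $\dimh f(X)\geq\Delta_d$.
\end{proposition}
\begin{proof}
For each approximate square $Q$, put $\rho(Q)=|f(X_Q)|$ and fix a point $z_Q\in X_Q$. In this proof, $C\geq1$ depends only on $X$, $f$ and $d$.

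\textbf{Step 1: volume and length.}
The squares of a given level $k$ can be divided into four classes so that any two in the same class are at least $m^{-k}$ apart. By \eqref{eq:qs}, the balls $B(f(z_Q),\rho(Q)/C)$ belonging to one class are disjoint. They lie in a fixed bounded subset of $\R^d$, so
\begin{equation}\label{eq:vol}
 \sum_{Q\text{ of level }k}\rho(Q)^d\leq C.
\end{equation}

Now let $b\geq2$, and let $Q$ be a square of level $k\geq\theta b/(1-\theta)$ above $\ii$. Then $L(k+b)\leq k$. The squares of level $k+b$ in $Q$ therefore form $N_{\ii(L(k),L(k+b)]}$ \emph{rows}, each consisting of $m^b$ adjacent squares which cross $Q$ from left to right. Along a row, consecutive points $z_{Q'}$ are at distance at most $Cm^{-k-b}$, while the first and the last are at distance at least $m^{-k}/2$. By \eqref{eq:qs} and the triangle inequality, every row $\mathcal R$ satisfies
\begin{equation}\label{eq:row}
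 \rho(Q)\leq C\sum_{Q'\in\mathcal R}\rho(Q').
\end{equation}

\textbf{Step 2: a random point.}
Let $0<\eps<\theta\log2$, and choose $b$ with $\log C<\eps b$ for the constant in \eqref{eq:row}. Fix a square $Q_0$ of level $k_0\geq\theta b/(1-\theta)$. We define random squares $Q_0\supset Q_1\supset\cdots$ of levels $k_r=k_0+rb$. Given $Q_r$, choose one of its rows uniformly, and then choose $Q_{r+1}$ in that row with probability proportional to $\rho$. The sets $X_{Q_r}$ shrink to a point $z\in X$. Let $\ii$ be the infinite word determined by the $Q_r$, and put $\q_k=\q(\ii|_k)$.

For a possible value $Q$ of $Q_r$, let $\mu(Q)=\mathbb P(Q_r=Q)$. Let $\pi(Q)$ be the product of the probabilities of the $r$ choices made within rows on the way to $Q$. Writing $k=k_r$, we have
\begin{equation}\label{eq:mu}
 \mu(Q_r)=\frac{\pi(Q_r)}{N_{\ii(L(k_0),L(k)]}},\qquad\pi(Q_r)\leq C^r\frac{\rho(Q_r)}{\rho(Q_0)},
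\end{equation}
where the inequality follows from \eqref{eq:row}. Define $\mu_r$, $\pi_r$ and $\rho_r$ by applying $-k^{-1}\log$ to $\mu(Q_r)$, $\pi(Q_r)$ and $\rho(Q_r)$. We claim that almost surely, for all large $r$,
\begin{gather}
 \mu_r=\pi_r+V(\q_{L(k)})+O(1/k),\qquad\rho_r\leq\pi_r+\eps,\label{eq:one}\\
 \mu_r\leq d\rho_r+\eps,\label{eq:two}\\
 \pi_r\leq\min\{H(\q_k),E(\q_{L(k)})\}+\eps.\label{eq:three}
\end{gather}

The relations \eqref{eq:one} follow from \eqref{eq:mu}. By \eqref{eq:vol}, the probability that $\mu(Q_r)<e^{-\eps k}\rho(Q_r)^d$ is at most $Ce^{-\eps k}$, so the Borel--Cantelli lemma gives \eqref{eq:two}.

For \eqref{eq:three}, note that at most $N_{\uu(L(k_0),L(k)]}$ possible values of $Q_r$ lie above a given word $\uu\in[m]^k$. By \eqref{eq:mu}, it follows that
\[
 \mathbb P\big(\ii|_k=\uu\text{ and }\pi(Q_r)\leq\lambda\big)\leq\lambda
\]
for every $\lambda>0$. Apply this with
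\[
 \lambda=e^{-kH(\q(\uu))}e^{-\eps k/2}\qquad\text{and with}\qquad\lambda=e^{-L(k)H(\q(\uu|_{L(k)}))}m^{-(k-L(k))}e^{-\eps k/2}.
\]
By \eqref{eq:types}, in each case the sum over $\uu$ is at most $(k+1)^me^{-\eps k/2}$. The Borel--Cantelli lemma now gives \eqref{eq:three}.

\textbf{Step 3: the local dimension.}
Combining \eqref{eq:one}--\eqref{eq:three}, we get
\[
 V(\q_{L(k)})\leq(d-1)H(\q_k)+2d\eps+o(1)
\]
along $k=k_r$. Since $\q_{k+1}-\q_k\to0$, the same holds as $k\to\infty$ through all integers. So Lemma~\ref{lem:frequencies} applies with $\tau=2d\eps$. We also have
\[
 \mu_r\geq\rho_r+V(\q_{L(k)})-\eps-o(1),\qquad0<\rho_r\leq E(\q_{L(k)})+2\eps,
\]
and $V\geq\theta\log2>\eps$ on $\mathcal P$. Hence, almost surely,
\[
 \liminf_{r\to\infty}\frac{\log\mu(Q_r)}{\log\rho(Q_r)}\geq t_\eps\coloneqq1+\min\left\{\frac{V(\q)-\eps}{E(\q)+2\eps}\colon V(\q)\leq(d-1)H(\q)+2d\eps\right\}.
\]

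\textbf{Step 4: mass distribution.}
Let $0<t<t_\eps$. For some $r_0$, the event $\Omega$ that $\mu(Q_r)\leq\rho(Q_r)^t$ for all $r\geq r_0$ has positive probability. Let $U\subset f(X)$ be a compact set of small positive diameter. Choose $r\geq r_0$ with $m^{-k_{r+1}}<|f^{-1}(U)|\leq m^{-k_r}$. The set $f^{-1}(U)$ meets $X_Q$ for at most nine squares $Q$ of level $k_r$. By \eqref{eq:qs}, each of them satisfies $\rho(Q)\leq C_b|U|$, where $C_b$ is independent of $U$. Therefore
\[
 \mathbb P\big(\Omega\cap\{f(z)\in U\}\big)\leq9C_b^t|U|^t.
\]
The mass distribution principle gives $\dimh f(X)\geq t$, and so $\dimh f(X)\geq t_\eps$. Finally, $t_\eps\to\Delta_d$ as $\eps\to0$, by compactness of $\mathcal P$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:upper} gives $\gdim{d}X\leq\Delta_d$. Every quasisymmetric image of $X$ in $\R^d$ has dimension at least $\Delta_d$: this is Proposition~\ref{prop:lower} if $N_{\min}\geq2$, and it follows from Theorem~\ref{thm:anttila} if $N_{\min}=1$, in which case $\Delta_d=1$. Since quasiconformal maps of $\R^d$ are quasisymmetric, we conclude that $\gdim{d}X=\Delta_d$.
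\end{proof}

\section*{AI disclosure}
This article, including its proofs, was written by an AI model.

\end{document}
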